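# Order of the transition in the long-range Potts chain: A variational approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the $q$-state Potts chain with couplings exactly equal to $1/r^{1+\sigma}$, near the borderline $\sigma=1$. For $q=3$ we prove that the transition is continuous on an interval $\sigma_0<\sigma<1$, so that the tricritical threshold satisfies $\sigma_c(3)<1$. At $\sigma=1$ we prove that the three-state chain has no latent heat and that its magnetization jumps by the universal amount $\beta_cm_c^2=1$. For general $q$ we obtain a dichotomy at $\sigma=1$: either $\beta_cm_c^2\ge 2q/(q-1)$, or all of these conclusions hold. The method glues together states of nearly minimal free energy and shows, scale by scale, that no competing phase can appear. No numerical simulation is used.

## I. Introduction

A Potts chain with ferromagnetic couplings $1/r^{1+\sigma}$ orders at low temperature when $0<\sigma\le1$ [1–3]. For $q\ge3$ the nature of the transition depends on $\sigma$. Monte Carlo studies find a first-order transition below a threshold $\sigma_c(q)$ and a continuous one above it [4–6]. Reynal and Diep [6] estimated $\sigma_c(3)=0.72(1)$ and argued that $\sigma_c(q)<1$, from simulations of at most 400 spins.

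The borderline $\sigma=1$ has been controversial. Renormalization-group arguments predict a Kosterlitz–Thouless transition [7], at which the magnetization jumps by an amount satisfying $\beta_cm_c^2=1$. Luijten and Meßingfeld measured $1.02(2)$ for $q=3$ [8]. A first-order transition was reported for $q\ge9$ in Ref. [5] and disputed in Ref. [6].

Much less has been proved. Biskup, Chayes and Crawford established a first-order transition for every $q\ge3$ and small $\sigma$ [9]. At $\sigma=1$ the inequality $\beta_cm_c^2\ge1$ is known [3], and any $\beta>1$ produces order if the nearest-neighbor coupling is made large [10,11]. For the Ising chain, continuity for $\sigma<1$ is known [12], and a recent preprint of Bhattacharya proves the universal jump [13]. These Ising proofs use random currents and the Lee–Yang theorem, which cannot exclude order–disorder coexistence for $q\ge3$.

We prove the following.

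1. At $\sigma=1$, for every $q\ge2$, latent heat at $\beta$ requires $\beta m^2\ge2q/(q-1)$. Moreover, either $\beta_cm_c^2=1$ or $\beta_cm_c^2\ge2q/(q-1)$.
2. If the first alternative holds, then $m_c=0$ for all $\sigma$ in an interval $(\sigma_0,1)$. This is what we mean by $\sigma_c(q)<1$.
3. The first alternative holds for $q=3$.

Thus the inequality $\sigma_c(3)<1$ of Ref. [6] and the jump measured in Ref. [8] become theorems for the model that was simulated. Our $\sigma_0$ is not explicit, and we do not decide the alternative for $q\ge4$.

The article is organized as follows. Section II introduces the model and the variational principle. Section III develops the gluing method, and Sec. IV gives a criterion for long-range order. The three results are derived in Sec. V.

## II. Model and variational principle

We take
$$
\mathcal H=-\sum_{x<y}J(y-x)\,\delta_{s_x,s_y},\qquad J(r)=r^{-1-\sigma},\qquad \tfrac12\le\sigma\le1 .
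$$
Let $v_1,\dots,v_q$ be the unit vectors pointing to the vertices of a regular simplex $\Delta$ centered at the origin. Put $S_x=v_{s_x}$ and
$$
\kappa=\frac{q-1}{2q}<\frac12 .
$$
Then $\delta_{s_x,s_y}=1/q+2\kappa\,S_x\cdot S_y$ and $|v_1-v_2|^2=1/\kappa$.

Finite systems are rings of $\Lambda$ sites, with couplings summed over periodic images. Let $P(\mathbf h)$ be the pressure in a reduced field $\sum_x\mathbf h\cdot S_x$, and let $p(h)=P(hv_1)-P(0)$. The spontaneous magnetization is $m=p'(0^+)$. We set $\beta_c=\inf\{\beta:m>0\}$ and $m_c=m(\beta_c)$.

We use the following facts [3].

- The magnetization increases with the couplings and is right-continuous in $\beta$, and $0<\beta_c<\infty$.
- If $m=0$, the Gibbs state is unique.
- At $\sigma=1$, $m>0$ implies $\beta m^2\ge1$. Hence $\beta_cm_c^2\ge1$.

We also use the random-cluster representation and its monotonicity in couplings and boundary conditions [14]. Clusters $\mathcal C$ receive independent uniform colors, so
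$$
e^{\Lambda[P(\mathbf h)-P(0)]+o(\Lambda)}=\mathbb E\prod_{\mathcal C}\frac1q\sum_ae^{|\mathcal C|\,\mathbf h\cdot v_a}. \tag{1}
$$

The function $p$ is convex and strictly increasing on $[0,\infty)$. For real $\ell>0$ we define a running magnetization and a running coupling by
$$
p(h_\ell)=\frac1\ell,\qquad m_\ell=\frac1{\ell h_\ell},\qquad K_\ell=\beta\,\ell^{1-\sigma}m_\ell^2 . \tag{2}
$$
These are continuous in $(\beta,\sigma,\ell)$, and $m_\ell$ decreases from $1$ to $m$.

A *state* is any translation-invariant probability measure on spin configurations. It is *symmetric* if it is also invariant under reflection and under color permutations. Let $M_k$ be the average of $k$ consecutive vectors $S_x$. With $w_k=J(k-1)-2J(k)+J(k+1)$ we have $J(r)=\sum_{k\ge2}w_k(k-r)_+$. The excess free energy of a state is therefore
$$
F(\nu)=\text{const}-\operatorname{ent}(\nu)-\kappa\beta\sum_{k\ge2}k^2w_k\,\nu(|M_k|^2), \tag{3}
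$$
where $\operatorname{ent}$ is the entropy per site and the constant makes $\min F=0$.

The functional $F$ is affine and lower semicontinuous, and its zeros are the equilibrium states. The variational principle [15] reads
$$
P(\mathbf h)-P(0)=\max_\nu\,[\mathbf h\cdot\nu(S_0)-F(\nu)]. \tag{4}
$$

Since
$$
J(r)=\frac1{\Gamma(1+\sigma)}\int_0^\infty\omega^\sigma e^{-\omega r}\,d\omega , \tag{5}
$$
the ring is reflection positive [16]. Let $B$ be a reflection-invariant event on $n$ consecutive sites. Divide a ring with $\Lambda\in2n\mathbb N$ into blocks of length $n$, and write $z_\Lambda^{\Lambda/n}$ for the probability that $B$ occurs in all of them. The chessboard estimate [16] says that $B$ occurs in $k$ given blocks with probability at most $z_\Lambda^k$. The same estimate holds for nonnegative functions in place of events.

Put $z(B)=\limsup z_\Lambda$. A state is *tiled by $B$* if it is the average over shifts of an $n$-periodic measure under which $B$ occurs in every block.

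**Lemma 1.** Every state satisfies $\nu(B)\ln(1/z(B))\le nF(\nu)+\ln2$. If $z(B)>0$, some state tiled by $B$ has $nF\le\ln(1/z(B))$. It can be taken symmetric if $B$ is color invariant.

*Proof.* The relative entropy of the $\Lambda$-site marginal of $\nu$ with respect to the ring is $\Lambda F(\nu)+o(\Lambda)$. For $z>z(B)$, the product of $1+\mathbf 1_B/z$ over all blocks has mean at most $2^{\Lambda/n}$ on large rings. The entropy inequality gives the first claim.

For the second, condition the ring on $B$ in every block and average over shifts. Take a limit point along a subsequence realizing $z(B)$, and use subadditivity of entropy. ∎

The next lemma controls unusually large block magnetizations.

**Lemma 2.** Suppose $K_{\ell'}\le\bar K$ for all $\ell'\le\ell$. For every state, every $k$ and every $\gamma>0$,
$$
\beta\ell^{1-\sigma}\,\nu\big[\operatorname{dist}(M_k,m_\ell\Delta)^2\big]\le\gamma+C_\gamma\,\ell\,[F(\nu)+1/k].
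$$
Here and in Sec. III, constants depend only on $q$, $\bar K$ and their subscripts.

*Proof.* The simplex is defined by $u_a\cdot y\le1$, where $u_a=-(q-1)v_a$. Let $\phi(t)$ and $\psi(t)$ be the logarithmic moment generating functions of $v_1\cdot v_a$ and $u_1\cdot v_a$, for a uniform color $a$.

Hoeffding's lemma gives $A\psi(t/A)\le\min(t,q^2t^2/8A)$ for $t\ge0$. Also $\phi(t)/t\to1$ as $t\to\infty$, and $\phi(t)\ge ct^2$ on bounded intervals. Hence $A\psi(t/A)\le(1+\gamma)\phi(t)$ for all $t\ge0$, once $A=A(\gamma)$ is large. Equation (1) and Jensen's inequality yield
$$
P(hu_a/A)-P(0)\le(1+\gamma)\,p(h)/A .
$$
By Eq. (4) with $h=h_\ell$, a state in which $u_a\cdot S_0$ has mean at least $(1+2\gamma)m_\ell$ has $F\ge\gamma/A\ell$. Lemma 1 now gives
$$
\nu\big[M_k\notin(1+2\gamma)m_\ell\Delta\big]\le qA\gamma^{-1}\ell\,[F(\nu)+1/k].
$$
Apply this at the scales $2^{-j}\ell$ and sum over $j\ge0$, using $\beta\ell^{1-\sigma}m^2_{2^{-j}\ell}\le2^{j/2}\bar K$. Renaming $\gamma$ finishes the proof. ∎

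## III. The gluing method

### A. Rationale

At $\sigma=1$, a wall between phases with mean spins $y$ and $y'$ costs $\kappa\beta|y-y'|^2\ln L$ and carries entropy $\ln L$. This is the argument of Thouless [17], made rigorous under clustering assumptions by Simon and Sokal [18]. For an order–disorder wall it suggests the threshold $\kappa\beta m^2=1$.

For $\sigma<1$ a competing phase might become visible only at a very large scale $L$, and we cannot afford the wall energy of all smaller scales. We therefore join two states only where they already agree on a long block.

Let $d_n(\nu_1,\nu_2)$ be the total variation distance between $n$-site marginals. A *scaling sequence* is a sequence of triples $(\beta,\sigma,L)$, with $L$ a positive integer, such that $\sigma\to1$, $K_\ell\le\bar K$ for $\ell\le L$, and
$$
\Psi(x)=\lim K_{2^xL}
$$
exists for every $x\in\mathbb Z$. Constant sequences with $\sigma=1$ are allowed. The function $\Psi$ is nonincreasing, with limit $\Psi_\infty$. The limit along the sequence is always taken before any other limit.

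A hat denotes multiplication by $(\beta L^{1-\sigma})^{1/2}$, and $g_\nu(k)=\nu(|\hat M_k|^2)$. Lemma 2 with $\ell=\min(k,L)$ gives
$$
g_\nu(k)\le C(1+L/k)^{1/2}\qquad\text{if }LF(\nu)\le1. \tag{6}
$$

There are reflection-invariant states $\mu$ with
$$
LF(\mu)\to0,\qquad \liminf\mu(\hat S_0\cdot v_1)\ge\sqrt{\Psi_\infty}. \tag{7}
$$
If $\Psi_\infty=0$, take a symmetric equilibrium state. Otherwise let $\ell/L\to\infty$ so slowly that $\hat m_\ell^2\to\Psi_\infty$, and take a maximizer in Eq. (4) for the field $h_\ell v_1$. Its mean $y$ along $v_1$ satisfies $F=h_\ell y-1/\ell\ge0$ and $F\ge h_Ly-1/L$. Thus $y\ge m_\ell$ and $LF\le h_\ell/(h_L-h_\ell)\to0$. We write $\bar\mu$ for the average of $\mu$ over color permutations.

### B. Energy–entropy inequality

Fix $x\ge0$ and put $n=2^xL$. Given two states, define a measure of mass $1-d_n$ on pairs of configurations by
$$
Q=\sum_\xi\min\{\nu_1(\xi),\nu_2(\xi)\}\;\nu_1(\cdot|\xi)\otimes\nu_2(\cdot|\xi),
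$$
where $\xi$ runs over configurations on $(-n,0]$. Let $D(u)$ be the $Q$-integral of the squared difference between the two averages of $\hat S$ on $I$, averaged over the two choices $I=(-u,0]$ and $I=(0,u]$.

**Lemma 3.** Fix $T\ge8$, and suppose $2^TnF(\nu_i)\le1$ for $i=1,2$. Far enough along the sequence,
$$
\frac1T\sum_{j=1}^Td_{2^jn}-d_n\le\frac{\kappa}{T\ln2}\sum_{n<u\le2^Tn}\frac{D(u)}u+CT^{-1/6}. \tag{8}
$$
For $n=L=1$, this also holds with $Q=\nu_1\otimes\nu_2$ and with $d_n$ replaced by $0$.

*Proof.* Put $r=\lfloor T^{1/3}\rfloor$ and $\lambda=1/(r2^Tn)$.

*Construction.* Consider a Markov chain that stores a label $i\in\{1,2\}$ and an infinite past of spins. At each step it attempts, with probability $\lambda$, to switch to the other label $i'$. If the last $n$ spins are $\xi$, the attempt succeeds with probability $\min\{1,\nu_{i'}(\xi)/\nu_i(\xi)\}$, and the stored past is then redrawn from $\nu_{i'}(\cdot|\xi)$. Next the chain draws one new spin from the conditional law of its current state, given the stored past, and outputs it.

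Both operations preserve the law in which $i$ is uniform and the past has law $\nu_i$. The outputs therefore form a state $\rho$. Let $\tilde{\mathbb E}$ denote expectation restricted to a switch at the origin, divided by $\lambda$. Under $\tilde{\mathbb E}$, the old and new configurations have law $Q$, with the two labels in random order. For the last assertion of the lemma, take $\xi$ empty throughout.

*Energy.* We compare the sum in Eq. (3) for $\rho$ and for $(\nu_1+\nu_2)/2$. Windows of length $k\le n$, and windows containing no attempt, contribute no difference. By Eq. (6), windows with two or more attempts or with $k>1/\lambda$ cost at most
$$
CL^{\sigma-1}\sum_kk^{-1-\sigma}\min(1,\lambda^2k^2)\le C\lambda .
$$

Suppose a single attempt splits a window into lengths $u$ and $u'$. Let $Y$ and $Y'$ be the differences between old and new averages of $\hat S$ on the two parts. By the symmetry between old and new, the cost is
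$$
\lambda(1-\lambda)^{u+u'-2}\,\kappa L^{\sigma-1}\,uu'\,w_{u+u'}\,Q(Y\cdot Y').
$$
This vanishes for $u\le n$. By Eq. (6), the terms with $u'\le n<u$ total $O(\lambda)$. For the others use $2Y\cdot Y'\le|Y|^2+|Y'|^2$ and $\sum_{u'}u'w_{u+u'}=J(u)$. The total cost is at most
$$
\lambda\Big[\kappa\sum_{n<u\le2^Tn}\frac{D(u)}u+C\ln r\Big]. \tag{9}
$$

*Entropy.* Let $Z_y$ indicate a switch at $y$. Conditioning on the stored data shows that the joint entropy rate of the spins and the $Z_y$ is at least
$$
\tfrac12[\operatorname{ent}(\nu_1)+\operatorname{ent}(\nu_2)]+\lambda(1-d_n)\ln(1/\lambda).
$$
Let $f>0$ be a function of the output with $\rho(f)\le1$ and $\lambda f\le1/2$. Using $\lambda f$ as a predicted probability for $Z_0=1$ gives
$$
H(Z_0|\text{spins})\le\lambda(1-d_n)\ln(1/\lambda)-\lambda\tilde{\mathbb E}\ln f+2\lambda .
$$
The entropy gained by $\rho$ is thus at least $\lambda(\tilde{\mathbb E}\ln f-2)$.

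To construct $f$, put $N_i=2^{ir}n$ and let $i^-=r\lfloor i/r\rfloor$. For $i^-<i<r^2$, choose an event $A$ on $N_{i^-}$ sites, depending only on $i^-$, with $\nu_1(A)-\nu_2(A)=d_{N_{i^-}}$. For $c\in\{0,1/r,\dots,1\}$, say that a site $y$ has *signature* $(c,+)$ in range $i$ if, for every $k\in[N_i,N_{i+1}]$:

- the frequency of $A$ over starting points in $(y-k,y]$ exceeds $c$;
- its frequency over starting points in $(y,y+k]$ is below $c$.

The signature $(c,-)$ reverses both inequalities.

Two sites with the same signature in range $i$ cannot be at a distance in $[N_i,N_{i+1}]$. So the sites with prescribed signatures in $j$ given ranges have density at most $2^{-rj}$. If $X$ counts the ranges in which the origin has a signature, then
$$
f=2^{rX}(2r+3)^{-r^2}
$$
satisfies both requirements.

Next to a switch, another attempt occurs within distance $2^{T+1}n$ with probability $O(1/r)$. Translates of $A$ that straddle the switch change the frequencies by at most $2^{-r}$. The marginals of $Q$ are dominated by $\nu_1$ and $\nu_2$, and each lacks mass $d_n$. Hence the difference of the two frequencies has $Q$-integral at least $d_{N_{i^-}}-d_n$. Since this difference is at most $1$, a signature in range $i$ has $\tilde{\mathbb E}$-mass at least
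$$
d_{N_{i^-}}-d_n-C/r-o_i .
$$
Here $o_i$ is the sum of the expected oscillations of the frequencies over $[N_i,N_{i+1}]$, under $\nu_1$ and $\nu_2$.

The oscillation inequality [19] states that the ergodic averages $\mathcal A_k\varphi$ of any stationary sequence satisfy
$$
\sum_i\Big\|\sup_{N_i\le k\le N_{i+1}}|\mathcal A_k\varphi-\mathcal A_{N_i}\varphi|\Big\|_2^2\le C\|\varphi\|_2^2 ,
$$
with an absolute constant. So the $o_i$ with a given $i^-$ sum to at most $C\sqrt r$. Since $d_k$ increases with $k$,
$$
\tilde{\mathbb E}\ln f\ge T\ln2\,\Big[\frac1T\sum_{j=1}^Td_{2^jn}-d_n-Cr^{-1/2}\Big].
$$
Combining this with Eq. (9), $F(\rho)\ge0$ and $F(\nu_i)\le r\lambda$ gives Eq. (8). ∎

We need a second form of this inequality. For a state $\nu$ and $t>0$ put
$$
U(x)=d_{2^xL}(\bar\mu,\nu)+\kappa\big[(1+t)\,g_\nu(2^xL)+(1+1/t)\,g_\mu(2^xL)\big].
$$
If $2^{x+T}LF(\nu)\le1$, then
$$
\frac1T\sum_{j=1}^TU(x+j)\le U(x)+C_tT^{-1/6}. \tag{10}
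$$

To see this, let $\hat M$ be the average over $(-n,0]$, which is common to both configurations. Let $\hat M'$ be the average over $I$. We compare each $\hat M'$ with $\hat M$, using $|y-y'|^2\le(1+t)|y|^2+(1+1/t)|y'|^2$. For $2^{j-1}n<u\le2^jn$,
$$
\nu(|\hat M'-\hat M|^2)=g_\nu(n)-g_\nu(2^jn)+e(u),
$$
where $e(u)=2\nu[(\hat M'-\hat M)\cdot\hat M']+g_\nu(2^jn)-g_\nu(u)$. In terms of the spectral measure $\Sigma$ of $\hat S$,
$$
|e(u)|\le C\int\min\Big(|\omega|u,\frac1{|\omega|u}\Big)\min\Big(1,\frac1{|\omega|n}\Big)\,d\Sigma(\omega).
$$
Therefore
$$
\sum_{u>n}\frac{|e(u)|}u\le C\int\min(1,(\omega n)^{-2})\,d\Sigma\le C\max_{n\le k\le2n}g_\nu(k)\le C .
$$
The same holds for $\bar\mu$, and Eq. (10) follows from Eq. (8).

### C. Stability of nearly optimal states

For $x\ge0$ define
$$
V_x(a)=\limsup\ \sup\{d_{2^xL}(\nu_1,\nu_2):\ \nu_i\text{ symmetric},\ 2^xLF(\nu_i)\le a\},
$$
and $V_\infty=\sup_xV_x(0^+)$. By a diagonal argument, $V_x(0^+)$ is attained along a subsequence by pairs with $LF\to0$.

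**Lemma 4.** If $V_\infty<1$, then $V_\infty=0$.

*Proof.* Suppose such pairs have $\nu_1(A)-\nu_2(A)\ge\varepsilon>0$ for events $A$ on $2^xL$ sites. We may take $A$ invariant under reflection and color permutations. Let $c$ be the midpoint of the two probabilities, and let $\varphi_y$ be the frequency of $A$ over $2^yL$ consecutive translates.

The second moments of $\varphi_y$ decrease with $y$. Pass to a subsequence on which they all converge. For $y'>y$, the difference of the second moments is the mean squared deviation between $\varphi_{y'}$ and the copies of $\varphi_y$ that compose it. It is small, uniformly in $y'$, once $y$ is large. Also $\nu_1(\varphi_{y'}\ge c+\varepsilon/4)\ge\varepsilon/4$.

Fix $\gamma>0$, take $y$ large, and then $y'-y$ large. Let $B_1$ be the event that, in a window of $2^{y'}L$ sites, all but a fraction $\gamma$ of the subwindows of length $2^yL$ contain $A$ with frequency above $c$. End effects are $O(2^{x-y}+2^{y-y'})$, so $\nu_1(B_1)\ge\varepsilon/8$. Define $B_2$ in the same way, with frequency below $c$. Then $\nu_2(B_2)\ge\varepsilon/8$.

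Lemma 1 gives symmetric states tiled by $B_1$ and $B_2$, with $2^yLF\le C2^{y-y'}/\varepsilon$. Their distance on $2^yL$ sites is at least $1-2\gamma-2^{1+y-y'}$. Letting $y'\to\infty$ gives $V_y(0^+)\ge1-2\gamma$. Hence $V_\infty=1$. ∎

**Lemma 5.** Suppose $V_\infty=0$ and $(1+t)\kappa\Psi_\infty\le1-c$, with $t,c>0$. For every $\eta>0$ there is $a>0$, depending only on $q,\bar K,t,c,\eta$, such that $V_x(a)<\eta$ for all large $x$.

*Proof.* Take $T_0\ll x_0\ll X$ and a symmetric $\nu$ with $2^XLF(\nu)\le1$. Put $U_\infty=\kappa(2+t+1/t)\Psi_\infty$. We write $\varepsilon$ for errors that vanish as $x_0\to\infty$.

By Lemma 2 and Eq. (7), $\mu(|\hat M_k-\sqrt{\Psi_\infty}\,v_1|^2)\le\varepsilon$ for $k\ge2^{x_0}L$. Therefore $g_\nu(k)\ge\Psi_\infty[1-d_k(\bar\mu,\nu)]-\varepsilon$, and
$$
U(x)\ge U_\infty+c\,d_{2^xL}(\bar\mu,\nu)-\varepsilon\qquad(x_0\le x\le X).
$$
On the other hand, Lemma 2 and $V_\infty=0$ give $U(x_0)\le U_\infty+\varepsilon$ for large $X$.

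Start a random walk at $x_0$. From $x$ it advances by an amount uniform in $\{1,\dots,T\}$, where $T=\min(x,X-x)$. It stops on reaching $[X-T_0,X]$. The expected number of steps with $T$ in a given dyadic interval is bounded. By Eq. (10), the expected total increase of $U$ is at most $C_tT_0^{-1/6}$. Thus
$$
c\,d_{2^{X-T_0}L}(\bar\mu,\nu)\le2\varepsilon+C_tT_0^{-1/6}.
$$
Choose $T_0$ large and $a=2^{-T_0}$, and use the triangle inequality. ∎

### D. Iteration scheme

Since $\kappa<1/2$, we can fix $t,\eta>0$, depending only on $q$, such that
$$
\eta+\kappa\,[(1+t)(1+\eta)+3\eta(1+1/t)]<\tfrac12 . \tag{11}
$$
Call the model *$a$-rigid at $L$* if any two symmetric states with $LF\le a$ satisfy $d_L\le\eta$.

**Lemma 6.** There is $a_*=a_*(q,\bar K)>0$ such that every $a>0$ admits a constant $A$ with the following property. Suppose that

- $1-\sigma\le1/A$;
- $K_\ell\le\bar K$ for $\ell\le L$, and $K_\ell\le1+\eta$ for $L/A\le\ell\le L$;
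- the model is $a$-rigid at $L$.

Then it is $a_*$-rigid at some $L'\in[2L,AL]$.

*Proof.* Let $a_*$ be given by Lemma 5 with $c=1/2$. Counterexamples with $A\to\infty$ would contain a scaling sequence with $\Psi\le1+\eta$. By Lemmas 4 and 5, we reach a contradiction once we show $V_\infty<1$. Consider symmetric states with $LF\to0$. Any two of them have $d_L\le\eta$.

Suppose $\Psi_\infty\le1-2\eta$. The squared diameter of $\Delta$ is $1/\kappa$, so Lemma 2 gives $\kappa D(u)\le\Psi_\infty+o(1)$ as $u/L\to\infty$. Equation (8) with $x=0$ and $T\to\infty$ yields $V_\infty\le\eta+\Psi_\infty<1$.

Suppose instead $\Psi_\infty>1-2\eta$. In the limit, Lemma 2 gives $g_\nu(L),g_\mu(L)\le1+\eta$, while $g_\mu(k)\ge\Psi_\infty$ for all $k$. Equation (10) with $x=0$ and $T\to\infty$ then bounds every $d_{2^yL}(\bar\mu,\nu)$ by the left side of Eq. (11). The triangle inequality gives $V_\infty<1$. ∎

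Because $a_*$ does not depend on $a$, this lemma can be iterated without loss.

## IV. A criterion for long-range order

### A. Block recursion

The following recursion is a variant of those in Refs. [10,11,20]. Consider a random edge configuration on a large ring, with parallel edges allowed. Some edges are declared *used*. Given these, the others have the conditional random-cluster law.

Divide the ring into cells of length $\ell$. A *coarse-graining* with parameters $(\vartheta,u)$ labels each cell good or bad, as a function of the used edges, so that:

- each good cell has a *core* of at least $\vartheta\ell$ sites;
- the cores in any run of consecutive good cells lie in one cluster of used edges;
- any $k$ pairwise nonadjacent cells are all bad with probability at most $u^k$;
- sites $x,y$ whose cells are at distance at least $r_0$ are joined by an unused edge of reduced coupling at least $b/|x-y|^2$.

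Put
$$
\tau=\max_{k\ge1}\sum_{r<r_0}\frac{kr}{(r+2k+1)^2},\qquad c_k=2e^\tau(k+1).
$$

**Lemma 7.** Let $0<K\le b\vartheta^2$. Let $N\ge r_0$ be a multiple of $8$, and let $1\le d<N/8$ be an integer. There is a coarse-graining with cell length $(N/2+1)\ell$, the same $b$, $r_0=3$, and
$$
\vartheta'=\vartheta\,\frac{N-8d}{N+2},\qquad
u'=\frac q{q-1}\sum_{k\ge1}\frac{(qNu)^k}{k!}\left[\Big(\frac{64c_k}{7N}\Big)^{K}+\Big(\frac{c_k}d+\frac{8c_k}N\Big)^{2K}\right]. \tag{12}
$$

*Proof.* Associate with each new cell a block of $N$ old cells whose middle half lies in that new cell. In the block, reveal the unused edges between cores at cell distance at least $r_0$. These join the runs into classes. Each bad cell is a class by itself.

Call the new cell good if one class has more than $3N/4$ cells and misses at most $4d$ cells of the middle half. Its cores in the middle half form the new core. Adjacent blocks overlap in $N/2-1$ cells, so their large classes meet. Finally, declare all edges inside blocks used. Only the bound on $u'$ remains to be proved.

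Condition on the old used edges. Let $k$ be the largest number of pairwise nonadjacent bad cells in the block. There are at most $2k$ bad cells and $k+1$ runs, and the new cell is good if $k=0$. By monotonicity, whatever the other edges, we may use the free random-cluster model on the runs. Color its classes independently.

Call a coloring *regular* if one color occupies more than $7N/8$ cells and misses at most $2d$ cells of the middle half. If the new cell is bad, split its classes into two groups as follows. If no class exceeds $3N/4$, make each group at least $N/4$ cells. Otherwise separate the largest class from the rest. In both cases, at most one cyclic shift of the colors of the second group gives a regular coloring. Hence
$$
\mathbb P(\text{bad})\le\frac q{q-1}\,\mathbb P(\text{irregular})\le\frac q{q-1}\,q^ke^{-E}, \tag{13}
$$
where $E$ is the least reduced energy of an irregular coloring, relative to a constant one.

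We use the rearrangement inequality of Garsia and Rodemich [21]. Among all partitions of an integer interval into two sets of given sizes, two subintervals minimize the number of cross pairs within any given distance. They therefore minimize the cross energy for every nonincreasing coupling.

Suppose an interval of cells splits into two groups with no common color, of sizes at least $n_1$ and $n_2$. Delete the bad cells and renumber the others. Cells now at distance $r\ge r_0$ are coupled by at least $K/(r+2k+1)^2$. At a distance $r<r_0$ there are at most $kr$ cross pairs. Rearrangement and comparison with an integral show that the cross energy $E'$ satisfies
$$
e^{-E'}\le[c_k(1/n_1+1/n_2)]^K .
$$

If no color exceeds $7N/8$, the colors split into two groups of at least $N/8$ cells each, so $1/n_1+1/n_2\le64/7N$. Otherwise an irregular coloring has more than $2d$ minority cells in the middle half. Cut the block there into two intervals, each with at least $d$ minority cells and $N/8$ majority cells. These two cases give the bracket in Eq. (12).

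Now sum over the $k$ nonadjacent bad cells, with weight at most $(Nu)^k/k!$. The blocks of nonadjacent new cells are separated by at least two old cells, so the bounds for different blocks multiply. ∎

Suppose the recursion can be continued indefinitely with $u\le1/2$ and $\vartheta\ge\vartheta_\infty>0$. For arbitrarily large cell lengths $\ell$, the chessboard estimate gives on large rings
$$
e^{\ell p(h)+o(1)}\ge\big\langle e^{h\ell M_\ell\cdot v_1}\big\rangle\ge\frac1{2q}\,e^{h\vartheta_\infty\ell}.
$$
Hence $m\ge\vartheta_\infty$.

This happens whenever $b\vartheta^2\ge K>1$ and $u\le u_0(q,K,r_0)$. Indeed, take $N\simeq1/qu$, $d\simeq\sqrt N$ and a fixed exponent $K'\in(1,K)$. Then $u'\le Cu^{K'}\le u/2$, and the relative losses of density are $O(\sqrt u)$ and summable.

### B. From rigidity to order

The last part of the next proof extracts a large cluster from a flat spin profile and then lowers $\beta$. Reference [13] proceeds similarly for the Ising chain.

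**Lemma 8.** Let a scaling sequence have $L\to\infty$ and $\Psi(x)\equiv\Psi>1$. Suppose the model is $a$-rigid at $L$, for a fixed $a\le1$. Then eventually $\beta>\beta_c$.

*Proof.* Fix a large multiple $N$ of $4$ and put $n=NL$.

*Flatness of $\mu$.* By Lemma 2 and Eq. (7), $M_k/m_L\to v_1$ in $L^2(\mu)$ whenever $k/L$ is bounded below. By Eq. (6), a sum of $k\le2n$ spins has second moment $O(m_L^2L^2(k/L)^{3/2})$. Kolmogorov's criterion then makes the convergence of the partial sums uniform.

Call a window *ordered* if, for some color $c$, every subinterval $I$ satisfies
$$
\Big|\sum_{x\in I}(S_x-m_Lv_c)\Big|\le\gamma m_LL .
$$
If $\gamma\to0$ slowly enough, a window of length $2n$ is ordered with $\mu$-probability tending to $1$. Let $B$ be the event that a window of length $n$ is not ordered.

*Cost of $B$.* We claim that eventually every symmetric $\nu$ tiled by $B$ has $LF(\nu)>a$. Otherwise, put $\rho=(1-\varepsilon)\mu+\varepsilon\nu$, and let $H_j$ be its entropy on $j$ sites.

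The Markov chain of memory $j$ with the same $(j+1)$-site marginals has entropy $H_{j+1}-H_j$ and the same mean spin. Its excess free energy is nonnegative. For $L\le j\le2n$, Eq. (3), Lemma 2 and Eq. (7) thus give
$$
H_{j+1}-H_j-\operatorname{ent}(\rho)\le F(\rho)+\kappa\beta\sum_{k>j}k^2w_k\operatorname{Var}_\rho(M_k)\le\frac{\varepsilon+o(1)}L+\frac{C\varepsilon+o(1)}j .
$$

Let $I_j$ be the mutual information between $j$ spins and the choice of $\mu$ or $\nu$. The left side above is at least $I_{j+1}-I_j$. Hence $I_{2n}-I_L\le C_N\varepsilon+o(1)$.

Let $h_2$ be the binary entropy. Since $d_{2n}(\mu,\nu)\to1$, we have $I_{2n}\to h_2(\varepsilon)$. Rigidity gives $1-d_L(\mu,\nu)\ge1/(2\,q!)$, and $I_L\le d_L\,h_2(\varepsilon)$. So $h_2(\varepsilon)\le2\,q!\,C_N\varepsilon$, which fails for small $\varepsilon$. This proves the claim.

*Truncation.* Remove the part $\omega<1/n$ from Eq. (5). The truncated model is reflection positive. The removed coupling has second differences between $0$ and $C(k+n)^{-3-\sigma}$. Its contribution to the sum in Eq. (3) is therefore nonnegative in every state. By Eq. (6), it is at most $C/n$ in an equilibrium state of the full model.

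Consequently $F\le F_{\rm trunc}+C/n$, with $C$ independent of $N$. The claim and Lemma 1 give $z(B)\le e^{C-aN}$ in the truncated model. By continuity, $z(B)<z:=2e^{C-aN}$ still holds at some $\beta'<\beta$ arbitrarily close to $\beta$. We now work at $\beta'$, keeping $L$, $m_L$ and $B$ fixed.

*Clusters.* Take cells of length $n/2$, each the middle half of a window of length $n$. Call a cell good if, given the clusters of the truncated model, $B$ has probability less than $q^{-2}$ in its window.

For a good cell and any two clusters, some coloring of the other clusters leaves the window ordered for all colors of these two. Recoloring one cluster shows that it is of one of two kinds, up to errors $C\gamma m_LL$: it is absent from the window, or it occupies $m_L|I|$ sites of every subinterval $I$.

Recoloring two clusters together shows that at most one is of the second kind. At least one is. Otherwise $M_n\cdot v_1/m_L$ would be a centered sum of independent $O(\gamma)$ terms lying within $\gamma$ of $1$ with probability at least $1/2q$. This contradicts the Chebyshev and Berry–Esseen inequalities.

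This cluster defines a core of density $(1-o(1))m_L$. Adjacent good cells share it, because their windows overlap.

If $k$ given cells are bad, the number $Y$ of their windows in which $B$ occurs has conditional mean at least $k/q^2$. The Cauchy–Schwarz inequality over even and odd windows, with the chessboard estimate, gives $\mathbb E\,z^{-Y/2}\le2^{k/2}$. By Jensen's inequality we may take $u=\sqrt2\,z^{1/(2q^2)}$.

Declare the truncated edges used, and sample the removed edges from their conditional random-cluster law. The resulting configuration is dominated by that of the full model. By Eq. (5), we have $b\vartheta^2\ge(1+\Psi)/2$ for some $r_0$ depending only on $\Psi$. For large $N$ we have $u\le u_0$, and hence $m(\beta')>0$. ∎

## V. Results

### A. The borderline case

**Theorem 1.** Let $\sigma=1$ and $\beta m^2<2q/(q-1)$. Then every equilibrium state is a mixture of color permutations of one ergodic state. In particular there is no latent heat at $\beta$. If moreover $\beta=\beta_c$, then $\beta_cm_c^2=1$.

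*Proof.* Use the constant sequence with $L=1$, for which $\Psi_\infty=\beta m^2$. By Lemma 2, every equilibrium state has mean spin in $m\Delta$. A limit of the states in Eq. (7) is an equilibrium state, and its ergodic components have mean $mv_1$. Fix one of them.

Let $\nu$ be any ergodic equilibrium state, with mean $y$. Since $y\in m\Delta$, some color satisfies $y\cdot mv_c\ge|y|^2$, and so $|y-mv_c|\le m$. Suppose $\nu$ differs from a copy of the fixed state with mean $mv_c$. Distinct ergodic states have $d_n\to1$, so the product form of Eq. (8) gives
$$
1\le\kappa\beta|y-mv_c|^2\le\kappa\beta m^2<1 .
$$
This contradiction proves the first assertion.

The symmetric equilibrium state is therefore unique. Compactness and lower semicontinuity of $F$ give $V_\infty=0$. By Lemma 5, for some $a>0$ the model is $a$-rigid at all large $L=2^x$.

If $\beta=\beta_c$ and $\beta_cm_c^2>1$, Lemma 8 applied along these scales gives $\beta_c>\beta_c$. Together with $\beta_cm_c^2\ge1$, this proves the equality. ∎

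### B. Change of regime

**Theorem 2.** Suppose $\beta_cm_c^2<2q/(q-1)$ at $\sigma=1$. There is $\sigma_0<1$ such that $m_c=0$ for all $\sigma\in(\sigma_0,1)$. For these $\sigma$ the critical Gibbs state is unique, and the critical isotherm satisfies
$$
p'(h)\le C\,h^{(1-\sigma)/(1+\sigma)}. \tag{14}
$$

*Proof.* Take any sequence $\sigma\uparrow1$, with $\beta=\beta_c(\sigma)$. Along a subsequence $\beta\to\beta_\infty$, where $0<\beta_\infty\le\beta_c(1)$. By Theorem 1, the limiting model has $\beta_\infty m^2\le1$. Hence it has $K_{L_0}<1+\eta$ for some $L_0$.

Put $\bar K=2\beta_c(1)+2$. By the preceding proof, for some $a\le\min(a_*,1)$ the limiting model is $2a$-rigid at all large dyadic scales. Take $A$ from Lemma 6 and fix such a scale $L_1\ge AL_0$.

The functional $F$ is continuous in $(\beta,\sigma)$, uniformly over states. So eventually the models in our sequence are $a$-rigid at $L_1$. They also satisfy $K_{L_0}<1+\eta$, and $K_\ell\le\bar K$ for $\ell\le L_0$.

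Suppose that, along a further subsequence, $K_\ell$ reaches $1+\eta$ at a first scale $L_*\ge L_0$. Since $K_\ell\le K_{L_0}(\ell/L_0)^{1-\sigma}$, we have $L_*\to\infty$. Iterating Lemma 6 gives $a$-rigid scales up to $L_*$, with successive ratios in $[2,A]$. Choose one of them, $L$, so that
$$
L\to\infty,\qquad L_*/L\to\infty,\qquad (L_*/L)^{1-\sigma}\to1 .
$$
For $L_0\le\ell\le L_*$, monotonicity of $m_\ell$ gives
$$
(1+\eta)(\ell/L_*)^{1-\sigma}\le K_\ell\le1+\eta .
$$
Thus $\Psi(x)\equiv1+\eta$. Lemma 8 gives $\beta>\beta_c(\sigma)$, a contradiction.

The original sequence was arbitrary. Hence $K_\ell$ is bounded at $\beta_c$ for all $\sigma$ in an interval $(\sigma_0,1)$. By Eq. (2), $p(h)\le Ch^{2/(1+\sigma)}$. Convexity gives Eq. (14), and in particular $m_c=0$. ∎

### C. Transition temperature of the three-state chain

**Theorem 3.** For $q=3$ and $\sigma=1$ we have $\beta_c\le3$. Consequently $\beta_cm_c^2=1$, there is no latent heat at $\beta_c$, and $\sigma_c(3)<1$.

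*Proof.* Since $m_c<1$ at finite $\beta$, the bound $\beta_c\le3$ verifies the hypothesis of Theorems 1 and 2. We show that $m>0$ at $\beta=3$.

Use the geometry of Lemma 7 with single sites as cells, $N=5600$ and $d=57$. The classes are now the clusters formed by all edges in the block. The first inequality in Eq. (13) applies unchanged. It remains to bound the probability of an irregular coloring in a free chain of $N$ sites.

Split $r^{-2}=J_1(r)+J_2(r)$, with $J_2=\min(r^{-2},20^{-2})$. Write $J_i(n_1,n_2)$ for the total coupling between adjacent intervals of lengths $n_1$ and $n_2$. Let $Z_1$ be the partition function for $J_1$, normalized so that constant colorings have weight $1$. Let $E_2$ be the least $J_2$-energy of an irregular coloring. Then
$$
\mathbb P(\text{irregular})\le\tfrac13Z_1\,e^{-3E_2}.
$$

*Long-range part.* The sequence $\sum_r\min(r,n)/r^2-\ln n$ decreases to $1+\gamma_E$, where $\gamma_E$ is Euler's constant. Also $J_1(20,20)=3.0727\ldots$. Hence, for $n_1,n_2\ge20$,
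$$
e^{-J_2(n_1,n_2)}\le4.47\,(1/n_1+1/n_2).
$$
Rearrangement and the two cases in the proof of Lemma 7 give
$$
e^{-E_2}\le\max\Big\{4.47\cdot\frac{64}{7N},\ \Big[4.47\Big(\frac1d+\frac8N\Big)\Big]^2\Big\}\le0.0073 .
$$

*Short-range part.* Keep only the interactions between adjacent monochromatic domains. A wall between domains of lengths $i$ and $j$ then has weight $G_{ij}=e^{-3J_1(i,j)}$, which decreases in each index. Call a domain long if its length is at least $20$. Regard $G$ as a $19\times19$ matrix, and put $y_i=G_{i,20}$. Direct evaluation gives the following upper bounds.

| Entry | Bound | Entry | Bound |
|---|---|---|---|
| $G_{11}$ | 0.0502 | $G_{33}$ | 0.0027 |
| $G_{12}$ | 0.0239 | $y_1$ | 0.00968 |
| $G_{13}$ | 0.0173 | $y_2$ | 0.00187 |
| $G_{14}$ | 0.0144 | $y_3$ | 0.00076 |
| $G_{22}$ | 0.0083 | $y_4$ | 0.000425 |
| $G_{23}$ | 0.0050 | $G_{20,20}$ | 0.0000995 |

By monotonicity, the Hilbert–Schmidt norm of $G$ is at most $0.12$, and $|y|^2\le1.01\times10^{-4}$. The strings of short domains between two consecutive long domains, including the empty string, have total weight
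$$
2G_{20,20}+4\,y^{T}(1-2G)^{-1}y\le7.31\times10^{-4}.
$$

We improve one term. When a single site separates long domains of different colors, we also keep the coupling between these two domains. It equals $\sum_r(r-1)J_1(r)=1.5265\ldots$, so the term $2y_1^2$ is multiplied by at most $0.0103$. Since $y_1\ge0.00967$, this saves at least $1.85\times10^{-4}$. The total weight is then $W\le5.5\times10^{-4}$.

Summing over the starting points of the strings gives a factor $(1+W)^N$. Each end of the chain contributes at most $1+2\sqrt{19}\,|y|/0.76\le1.116$. Colorings with no long domain contribute at most $19\sum_{j\ge294}0.24^j$ to $Z_1/3$. Altogether $Z_1/3\le1.25\,e^{NW}$.

We have obtained a coarse-graining with $b=3$, $r_0=3$ and
$$
\vartheta=\frac{5144}{5602}>0.9182,\qquad u\le\tfrac32\cdot1.25\,e^{3.08}\,(0.0073)^3<1.6\times10^{-5}.
$$

*Recursion.* For $r_0=3$ we have $\tau=0.1425$, so $c_k\le2.31(k+1)$. For $s=2,\ 2.5,\ 4,\ 5$, the sums $\sum_{k\ge1}(k+1)^s/k!$ are at most $12.6$, $22.1$, $140.4$ and $551$, respectively. Every step below has $3Nu\le1$.

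First apply Eq. (12) with $K=2.5$, $N=20800$ and $d=180$. It gives
$$
u\le1.09\times10^{-6}+0.41\times10^{-6}=1.5\times10^{-6},\qquad \vartheta\ge0.8545 .
$$
Then, for $j=0,1,\dots$, use $K=2$, $N=220000\cdot4^j$ and $d=550\cdot2^j$. If $u\le1.5\times10^{-6}\,4^{-j}$, Eq. (12) gives $u'\le2.5\times10^{-7}\,16^{-j}$, which continues the induction.

The relative losses of density in these steps sum to less than $0.041$. Thus $\vartheta\ge0.819$ and $3\vartheta^2>2$ at every step, so the choice $K=2$ is legitimate. We conclude that $m\ge0.819$ at $\beta=3$. ∎

## VI. Conclusion

The three-state chain with pure power-law couplings has a continuous transition for $\sigma$ just below $1$. At $\sigma=1$ its magnetization jumps by exactly $\beta_c^{-1/2}$, while its energy remains continuous. Since a first-order transition occurs at small $\sigma$ [9], both regimes seen in simulations are now established in the same model.

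For $q\ge4$ the same conclusions follow from the single inequality $\beta_c\le2q/(q-1)$ at $\sigma=1$, which we have not proved. It appears to hold in the disputed case $q=9$: a linear extrapolation of the temperatures in Table I of Ref. [6] suggests $\beta_c\approx1.9$, against a threshold of $2.25$. Proving it would require a sharper first step than that of Sec. V C. An explicit value of $\sigma_0$, and the location of $\sigma_c(q)$ itself, also remain open.
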